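\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dr}{\mathcal{D}_{\mathrm{re}}}
\newcommand{\Di}{\mathcal{D}_{\mathrm{im}}}

\begin{document}

\title[Self-similar blow-up for NLS]{Self-similar blow-up for the focusing nonlinear Schr\"odinger equation in the whole intercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Singularities of the mass-supercritical focusing nonlinear Schr\"odinger equation have long been expected to be self-similar. Finite-energy self-similar profiles were known to exist for powers close to the mass-critical one and, by computer-assisted proofs, in two further cases. We prove that infinitely many smooth radial profiles exist in every dimension $d$ whenever the critical regularity satisfies $0<s_c<\sqrt d$. This contains the whole intercritical range, the energy-critical power, and every mass-supercritical power when $d\le4$. The proof uses no numerical input. For $s_c<1$ we also construct $H^1$ solutions of any prescribed mass and energy which blow up with these profiles. On the line, a repulsive delta potential is allowed.
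\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

This paper concerns the singularities of the equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+\gamma\delta u+|u|^{p-1}u=0,\qquad (t,x)\in I\times\R^d,
\end{equation}
where $p>1+4/d$. Either $\gamma=0$ and $d\ge1$, or $\gamma<0$ and $d=1$. In the second case $\gamma\delta$ is a repulsive Dirac potential at the origin. Put
\[
a:=\frac2{p-1},\qquad s_c:=\frac d2-a>0.
\]
For $s_c<1$ the equation is locally well-posed in $H^1$, solutions are unique in $L^\infty_tH^1_x$, and the quantities
\[
M(u):=\|u\|_{L^2}^2,\qquad
E_\gamma(u):=\frac12\|\nabla u\|_{L^2}^2-\frac\gamma2|u(0)|^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1}
\]
are conserved \cite{Caz03,FOO08}.

Sharp criteria for blow-up are available. For the delta potential, Ikeda and Inui \cite{IkIn17} treated solutions below a mass-energy threshold. The following result describes even solutions on that threshold. Here $Q_\omega$ is the positive even $H^1$ solution of $-Q''+\omega Q=Q^p$, and
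\[
K_\gamma(u):=\|u'\|_{L^2}^2-\frac\gamma2|u(0)|^2-\frac{p-1}{2(p+1)}\|u\|_{L^{p+1}}^{p+1}.
\]

\begin{theorem}[Threshold dichotomy (Gustafson--Inui \cite{GuIn23})]\label{thmGI}
Let $d=1$, $p>5$, $\gamma<0$ and $0<\omega\le\gamma^2/4$. Let $u_0\in H^1$ be even, with $M(u_0)=2M(Q_\omega)$ and $E_\gamma(u_0)=2E_0(Q_\omega)$. The solution scatters if $K_\gamma(u_0)>0$. It blows up if $K_\gamma(u_0)<0$ and $xu_0\in L^2$.
\end{theorem}

The blow-up statement comes from the virial identity, as in Glassey's theorem \cite{Gla77}. So do the recent results of Yang \cite{Yan26} and Liu--Yang \cite{LiYa26}, which remove the finite variance assumption for $d\ge2$ and $s_c\le1/2$. Such arguments proceed by contradiction and do not describe the singularity.

A description has been expected since the work of Zakharov \cite{Zak72}; see \cite{LPSS88,ZaKu86} and the book \cite{SuSu99}. Near a singular point, the solution should look like
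\begin{equation}\label{U}
U(t,x)=\lambda(t)^{-a-i/b}P\Big(\frac x{\lambda(t)}\Big),\qquad\lambda(t)=\sqrt{2b|t|},\quad t<0,
\end{equation}
for some $b>0$. The function $U$ solves \eqref{NLS} with $\gamma=0$ exactly when
\begin{equation}\label{P}
\Delta P-P+ib(aP+y\cdot\nabla P)+|P|^{p-1}P=0.
\end{equation}

\begin{definition}[admissible profile]
A smooth radial solution $P$ of \eqref{P} is an \emph{admissible profile} if $|P|$ is positive and strictly decreasing in $|y|$ and, for some $B\ne0$ and every multi-index $\alpha$,
\begin{equation}\label{tail}
P(y)=B|y|^{-a-i/b}\big(1+O(|y|^{-2})\big),\qquad\partial^\alpha P(y)=O(|y|^{-a-|\alpha|})\quad\text{as }|y|\to\infty.
\end{equation}
\end{definition}

\begin{remark}\label{rmk11}
\begin{enumerate}
\item A general radial solution of \eqref{P} also has a rapidly oscillating tail, of the form $e^{-ib|y|^2/2}|y|^{a-d+i/b}$, which carries infinite energy when $s_c\le1$. Its absence is one complex condition on the two real parameters $b$ and $|P(0)|$.
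\item If $s_c<1$, an admissible profile belongs to $\dot H^1\cap L^{p+1}$, and $E_0(P)=0$. Indeed, by \eqref{tail} the energy flux of $U$ through large spheres tends to zero. Hence $E_0(U(t))=\lambda(t)^{2s_c-2}E_0(P)$ is constant.
\end{enumerate}
\end{remark}

Numerical computations by Budd--Chen--Russell \cite{BCR99} and Plech\'a\v c--\v Sver\'ak \cite{PlSv01} indicate an infinite family of profiles. To our knowledge, the rigorous existence results are the following.

\begin{theorem}[Known profiles]\label{known}
Equation \eqref{P} has a nonzero radial finite-energy solution for some $b>0$ in these cases.
\begin{enumerate}
\item $s_c>0$ is sufficiently small depending on $d$ (Bahri--Martel--Rapha\"el \cite{BMR21}; see \cite{KoLa95,RoKa02} for earlier work with non-integer dimension).
\item $(d,p)=(3,3)$ (Donninger--Sch\"orkhuber \cite{DoSc24}, Dahne--Figueras \cite{DaFi24}).
\item $(d,p)=(1,5.6)$ (Dahne--Figueras \cite{DaFi24}).
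\end{enumerate}
\end{theorem}

Case (1) is a perturbation of the ground state. Cases (2) and (3) are computer-assisted and give finitely many profiles. Stable blow-up at the self-similar rate for small $s_c$ is due to Merle--Rapha\"el--Szeftel \cite{MRS10}, and stability of profiles is studied by Li \cite{Li23}. The purpose of this paper is to settle the existence question for all intercritical powers.

\subsection{Main result}

\begin{theorem}[Existence of profiles]\label{main}
Let $d\ge1$, $p>1$ and $0<s_c<\sqrt d$. There is a sequence $b_j\to0^+$ such that \eqref{P} with $b=b_j$ has a real-analytic admissible profile $P_j$. Moreover,
\[
\sup_{y\in\R^d}\big|\log|P_j(y)|-f_0(b_j|y|)\big|\le Cb_j^2,
\]
where $f_0$ is the function constructed in Section \ref{seclimit}.
\end{theorem}

For $s_c<1$ the profiles have finite energy but infinite mass. They can be localized.

\begin{theorem}[Self-similar blow-up in the energy space]\label{mainH1}
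Let $0<s_c<1$, let $P$ be an admissible profile, and define $U$ by \eqref{U}. Let $J\ge1$, and let $x_1,\dots,x_J\in\R^d$ be distinct points, all nonzero if $\gamma<0$. Let $M_*>0$ and $E_*\in\R$. There are $T>0$, functions $\chi,\varphi\in C_c^\infty(\R^d)$ with $\chi=1$ near $0$, and a solution $u\in C([-T,0);H^1)$ of \eqref{NLS} such that $M(u)=M_*$, $E_\gamma(u)=E_*$, and
\[
u(t)-\sum_{j=1}^J\big(\chi U(t)\big)(\cdot-x_j)\to\varphi\quad\text{in }H^1\text{ as }t\to0^-.
\]
If the set $\{x_j\}$ is invariant under $x\mapsto-x$, then $u$ can be chosen even.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem \ref{main} covers every intercritical power in every dimension, and the energy-critical power for every $d\ge3$. Since $s_c<d/2$, it covers all $p>1+4/d$ when $d\le4$.
\item In particular, monotonicity of $|P|$ does not single out one profile.
\item The solutions in Theorem \ref{mainH1} satisfy
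\[
\|\nabla u(t)\|_{L^2}\sim\sqrt J\,\|\nabla P\|_{L^2}\,|2bt|^{-(1-s_c)/2}.
\]
Thus the scaling lower bound on the blow-up rate \cite{Caz03} is attained for every intercritical power.
\item Take $d=1$, $\{x_j\}=\{\pm1\}$ and $(M_*,E_*)=(2M(Q_\omega),2E_0(Q_\omega))$. We obtain, for every $p>5$, even solutions on the threshold of Theorem \ref{thmGI} whose singularity is described completely.
\end{enumerate}
\end{remark}

\subsection{Idea of proof}

We fix $p$ and treat $b$ as a semiclassical parameter. At $b=0$ the amplitude and phase of $P$ solve a self-similar Euler system with negative pressure. This hydrodynamic view of collapse appears in \cite{ZaKu86}. For the defocusing equation it is the basis of \cite{MRRS22}. In our case the Euler system has a smooth solution on the whole real axis, and it can be corrected to any order in $b$. The oscillating tail that remains is exponentially small in $1/b$, and we must make it vanish exactly. This is a selection problem beyond all orders, in the sense of Kruskal and Segur \cite{KrSe91}.

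We solve it without computing the exponentially small term. The model is a classical fact about Fourier transforms: an even analytic function with a positive transform has its nearest singularity on the imaginary axis. The key observation is that, when $s_c<\sqrt d$, the Euler profile is regular on the \emph{whole imaginary axis}.

Put $\omega=1/b$ and allow $\omega$ to be complex. We solve the profile equation along two complex rays, one close to the real axis and one close to the imaginary axis. On each ray there is exactly one solution which is regular at the origin and stays close to the Euler profile. Let $A_1(\omega)$ and $A_2(\omega)$ be the values of the logarithmic amplitude at the origin. They have three properties.
\begin{enumerate}
\item $A_1-A_2$ is holomorphic and exponentially small for large $\omega$ in the closed first quadrant.
\item $A_2(\omega)$ is real for real $\omega$.
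\item If $\omega$ and $A_1(\omega)$ are real, the corresponding solution gives an admissible profile.
\end{enumerate}
By Landau's theorem on Laplace transforms, (1) forces $\im(A_1-A_2)$ to vanish at arbitrarily large real $\omega$. Then (2) and (3) finish the proof.

For (1) we use an iteration on shrinking discs, as in Neishtadt's averaging theorem \cite{Nei84}. For (2) we use the dilation argument of Aguilar and Combes \cite{AgCo71}. Theorem \ref{mainH1} is proved by integrating backward from the blow-up time, a method that goes back to Merle \cite{Mer90}, with an approximate solution of high order as in \cite{MRS14}.

\subsection{Notation}

We write $s=s_c$, so that $2a=d-2s$. We assume $0<s<\sqrt d$ throughout. In Sections 2--4, the constants $C,c>0$ depend only on $d$ and $p$ unless stated otherwise, and $\omega$ always means $1/b$. A prime denotes $d/d\rho$, and $D=\rho\,d/d\rho$.

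\section{Preliminaries}

\subsection{Reduction to amplitude and phase}

Let $f$ and $w$ be real-valued, with $f$ even and $w$ odd. Set
\begin{equation}\label{madelung}
P(y)=\exp\Big(f(\rho)+\frac ib\int_0^\rho\Big(w(\tau)-\frac\tau2\Big)d\tau\Big),\qquad\rho=b|y|.
\end{equation}
Dividing \eqref{P} by $P$ and taking imaginary and real parts gives the equivalent system
\begin{align}
w'+\frac{d-1}\rho w+2f'w&=s,\label{mass}\\
b^2\Big(f''+\frac{d-1}\rho f'+(f')^2\Big)&=w^2-\frac{\rho^2}4+1-e^{(p-1)f}.\label{bern}
\end{align}
This system is holomorphic. We shall study it for complex $\rho$, $b$, $f$ and $w$.

\subsection{The limit profile}\label{seclimit}

We look for a solution $(f_0,w_0)$ with $b=0$ in the form $w_0=\rho h$. Define
\[
V:=1+\rho^2\big(h^2-\tfrac14\big),\qquad N:=V+2a\rho^2h^2,\qquad q(h):=(d-1)h^2-sh+\tfrac14,
\]
and consider
\begin{equation}\label{euler}
Dh=s-dh+\frac{2a\rho^2h\,q(h)}N,\qquad Df_0=-\frac{a\rho^2q(h)}N,\qquad h(0)=\frac sd,\quad f_0(0)=0.
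\end{equation}
The first equation implies
\begin{equation}\label{DV}
DV=-\frac{2\rho^2q(h)}N\,V.
\end{equation}
Hence $V=e^{(p-1)f_0}$, which is \eqref{bern} with $b=0$. Also $Dh+dh+2hDf_0=s$, which is \eqref{mass}. With $h_*:=s/(d+2a)$, the first equation in \eqref{euler} can be written as
\begin{equation}\label{euler2}
N\,Dh=s-dh+(d+2a)\rho^2\big(\tfrac14-h^2\big)(h-h_*).
\end{equation}
Note that $0<h_*<s/d<1/2$.

\begin{lemma}\label{lemq}
We have $q(1/2)=a/2$ and $q(h_*)=\frac14-(1+2a)h_*^2$. Moreover, $q>0$ on $[h_*,1/2]$.
\end{lemma}

\begin{proof}
Since $h_*=s/(2(d-s))$, a computation gives the value of $q(1/2)$ and
\[
q(h_*)=\frac14-(1+2a)h_*^2=\frac{(d-2s)(d-s^2)}{4(d-s)^2}>0.
\]
If $d=1$, then $q(h)=\frac14-sh>0$ for $h\le1/2$. If $d\ge2$ and $s<1$, the discriminant $s^2-(d-1)$ is negative. If $s\ge1$, the vertex $s/(2(d-1))$ is at most $h_*$, so $q$ increases on $[h_*,\infty)$.
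\end{proof}

This lemma is the only place where the assumption $s<\sqrt d$ enters.

\begin{lemma}\label{lemaxes}
System \eqref{euler} has an even holomorphic solution near $0$. It continues along the positive real and imaginary half-axes, where $h$ and $f_0$ are real and $N>0$.
\begin{enumerate}
\item On the real half-axis, $s/d<h<1/2$, $h=\frac12+O(\rho^{-2})$, and $N/\rho^2\to a/2$.
\item On the imaginary half-axis, $h_*<h<s/d$, $h\to h_*$, and $N/\rho^2\to-q(h_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near the origin we solve
\[
h(\rho)=\frac sd+\int_0^1\tau^{d-1}\Big(\frac{2a\rho^2h\,q(h)}N\Big)(\tau\rho)\,d\tau
\]
by contraction among bounded even holomorphic functions on a small disc. The solution has real Taylor coefficients. It satisfies $h=s/d+h_2\rho^2+O(\rho^4)$, where $h_2=2as\,q(s/d)/(d(d+2))>0$. So the stated bounds on $h$ hold for small $\rho\ne0$ on both axes.

(1) As long as $N>0$, equation \eqref{DV} gives $V>0$, and therefore $N>2a\rho^2h^2$. By \eqref{euler2}, $Dh>0$ at $h=s/d$ and $Dh<0$ at $h=1/2$. Thus $h$ stays between these values and the solution is global. The inequality $V>0$ means that $0<\frac14-h^2<\rho^{-2}$, which gives the asymptotics.

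(2) Now $\rho^2<0$. As long as $N>0$, \eqref{euler2} gives $Dh>0$ at $h=h_*$ and $Dh<0$ at $h=s/d$. So $h$ stays between these values. From \eqref{euler},
\[
DN=2(N-1)+2(1+2a)\rho^2h(s-dh)+\frac{4a(1+2a)\rho^4h^2q(h)}N.
\]
By Lemma \ref{lemq}, this is positive when $N>0$ is small and $|\rho|$ lies in a given compact subset of $(0,\infty)$. Hence $N$ cannot approach zero at finite $\rho$, and the solution is global.

Finally, $0<N\le1+|\rho|^2/4$. For each $\epsilon>0$, \eqref{euler2} then gives $Dh\le-c_\epsilon<0$ whenever $h\ge h_*+\epsilon$ and $|\rho|$ is large. Thus $h\to h_*$. The limit of $N/\rho^2$ follows from Lemma \ref{lemq}.
\end{proof}

We introduce the variable
\[
\zeta:=\int_0^\rho\Omega,\qquad\text{where }\ \Omega^2:=\frac2aN=(p-1)V+4w_0^2,\quad\Omega(0)>0.
\]
It maps each of the two half-axes onto itself. For $R_0,\theta_0>0$ define
\[
\Dr:=\{|\zeta|<R_0\}\cup\{|\arg\zeta|<\theta_0\},\qquad
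\Di:=\{|\zeta|<R_0\}\cup\{|\arg\zeta-\tfrac\pi2|<\theta_0\}.
\]

\begin{lemma}\label{lemsector}
If $R_0$ and $\theta_0$ are small, then $\rho$, $h$, $f_0$ and $\Omega$ are holomorphic functions of $\zeta$ on $\Dr$ and on $\Di$, and $h\Omega\ne0$ there. The image under $\rho(\cdot)$ of a sector around either half-axis contains a sector around that half-axis. As $|\zeta|\to\infty$ in either domain, $\zeta/\rho^2$ has a nonzero limit, $\rho\Omega/\zeta\to2$, and $Df_0$ is bounded. Moreover,
\begin{align*}
&h\to\tfrac12,\quad V=O(|\rho|^{-2})&&\text{in }\Dr,\\
&h\to h_*,\quad V/N\to(\tfrac14-h_*^2)/q(h_*)>0&&\text{in }\Di.
\end{align*}
\end{lemma}

\begin{proof}
Put $z=\rho^{-2}$. In the time variable $\log\rho$, the pair $(z,h)$ solves the autonomous holomorphic system
\[
Dz=-2z,\qquad Dh=s-dh+\frac{2ah\,q(h)}{z+(1+2a)h^2-1/4}.
\]
On each half-axis, away from the origin, Lemma \ref{lemaxes} shows that the orbit stays in a compact subset of the domain of the vector field. It converges to the equilibrium $(0,1/2)$ or $(0,h_*)$. So the solution extends to a horizontal strip in $\log\rho$. By Gronwall's inequality, its distance to the equilibrium is at most a constant times that distance at the nearest point of the central line.

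The asymptotics of Lemma \ref{lemaxes} therefore hold uniformly in narrow sectors. Near the real axis we get $Df_0=-a+O(|\rho|^{-2})$, and hence $V=e^{(p-1)f_0}=O(|\rho|^{-2})$. In both sectors $\Omega/\rho$ has a nonzero limit.

The derivative of $\log\zeta$ with respect to $\log\rho$ is $\rho\Omega/\zeta$. It is positive on the central line and tends uniformly to $1$ and $2$ at the two ends of the strip. On a narrower strip it is bounded and its real part is bounded below by a positive constant. Thus $\log\rho\mapsto\log\zeta$ is bi-Lipschitz there, and its image contains a strip. Near the origin we use the inverse function theorem.
\end{proof}

\subsection{Normal form}

Write $\partial=d/d\zeta$ and $L=\partial^2+\frac{d-1}\zeta\partial$. Define
\begin{gather*}
\nu:=\frac VN,\qquad\kappa:=\frac{1-\nu}2,\qquad\alpha_0:=\frac{s\zeta}{w_0\Omega},\qquad\alpha:=\alpha_0\nu,\\
\beta:=\frac{\partial\Omega}\Omega+(d-1)\Big(\frac1{\rho\Omega}-\frac1\zeta\Big)+2\partial f_0,\qquad
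e_0:=\frac1{\Omega^2}\Big(f_0''+\frac{d-1}\rho f_0'+(f_0')^2\Big).
\end{gather*}
These functions are holomorphic on both domains. Near $0$, $\beta$ is odd and the others are even, with $\kappa(0)=0$ and $\alpha(0)=d$. We use the weight
\[
m(\zeta):=(1+|\zeta|)^{-2}\ \text{ on }\Dr,\qquad m(\zeta):=1\ \text{ on }\Di.
\]
After decreasing $R_0$ and $\theta_0$, Lemma \ref{lemsector} and Cauchy's estimates give
\begin{equation}\label{coef}
|\beta|+|\alpha_0|+|\partial\alpha_0|\le C,\qquad|e_0|+|\nu|+|\partial\nu|+|\partial^2\nu|\le Cm.
\end{equation}
On $\Di$, the function $\alpha$ has a positive limit at infinity.

We replace $(f,w)$ by new unknowns $(\psi,n)$, setting
\begin{equation}\label{change}
f=f_0+\phi,\quad w=w_0e^{-\eta},\qquad\phi=\psi+\kappa n,\quad\eta=2\psi-\nu n.
\end{equation}
Equivalently, $n=2\phi-\eta$ and $\psi=\nu\phi+\kappa\eta$. Note that $f(0)=\psi(0)$. We also write $v:=b\partial\psi$.

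\begin{lemma}\label{lemnormal}
In the variables \eqref{change}, the system \eqref{mass}--\eqref{bern} becomes
\begin{equation}\label{NF}
\begin{cases}
b^2L\psi+\psi=F(\zeta,\psi,v,n),\\
\zeta\partial n+\alpha n=2\alpha_0\psi+G(\zeta,\psi,n).
\end{cases}
\end{equation}
The functions $F$ and $G$ are holomorphic in all their arguments and in $b$. Near $\zeta=0$ they are invariant under $(\zeta,v)\mapsto(-\zeta,-v)$. If $|b|\le1$ and
\begin{equation}\label{poly}
|\psi|/m,\ |v|/m,\ |n|\le\epsilon\le1/2,
\end{equation}
then
\begin{equation}\label{FG}
|F+b^2e_0|\le Cm(|b|\epsilon+\epsilon^2),\qquad|G|\le Cm\epsilon^2.
\end{equation}
On the set \eqref{poly}, $F/m$ and $G/m$ are Lipschitz in $(\psi/m,v/m,n)$, with constant $C(|b|+\epsilon)$.
\end{lemma}

\begin{proof}
Divide \eqref{mass} by $w$ and subtract the same identity for $(f_0,w_0)$. This gives $n'=s(e^\eta-1)/w_0$, that is,
\begin{equation}\label{slow}
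\zeta\partial n=\alpha_0(e^\eta-1).
\end{equation}
This is the second equation of \eqref{NF}, with $G=\alpha_0(e^\eta-1-\eta)$.

Next, $(p-1)V=\nu\Omega^2$ and $2w_0^2=\kappa\Omega^2$. Dividing \eqref{bern} by $\Omega^2$ therefore gives
\[
b^2\big(L\phi+\beta\partial\phi+(\partial\phi)^2+e_0\big)+\psi+\mathcal N=0,
\]
where
\[
\mathcal N:=\frac\nu{p-1}\big(e^{(p-1)\phi}-1-(p-1)\phi\big)+\frac\kappa2\big(1-e^{-2\eta}-2\eta\big).
\]
By \eqref{slow}, $\partial\phi=\partial\psi+H$ with
\begin{equation}\label{H}
H(\zeta,\psi,n):=n\,\partial\kappa+\frac{\kappa\alpha_0}\zeta(e^\eta-1).
\end{equation}
Differentiating once more and using \eqref{slow} again, we obtain the first equation of \eqref{NF} with
\[
F=-b^2e_0-b^2\Big(H_\zeta+\frac{d-1}\zeta H+\frac{H_n}\zeta\alpha_0(e^\eta-1)+\beta H\Big)-b(H_\psi+\beta)v-(v+bH)^2-\mathcal N.
\]
Subscripts denote partial derivatives. Since $\kappa$ is even and vanishes at $0$, the function $H$ is odd in $\zeta$ near $0$. Hence $H/\zeta$ and $H_n/\zeta$ are holomorphic, and $F$ has the stated parity.

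Suppose that $|\psi|/m$, $|v|/m$ and $|n|$ are at most $\epsilon\le1$. By \eqref{coef},
\begin{gather*}
|\eta|+|H_\zeta|\le C\epsilon m,\qquad|H|\le C\epsilon m\min(1,|\zeta|),\\
|H_\psi|+|H_n/\zeta|\le C,\qquad|\mathcal N|\le C(|\nu||\phi|^2+|\eta|^2)\le C\epsilon^2m.
\end{gather*}
This proves \eqref{FG} for $\epsilon\le1$. The Lipschitz bounds follow from Cauchy's estimates on the polydisc of radius $2\epsilon$.
\end{proof}

The only solution of $\zeta\partial n+\alpha n=g$ on a segment $[0,\zeta]$ that is bounded near $0$ is
\[
\mathcal Sg(\zeta):=\int_0^1\exp\Big(-\int_\tau^1\alpha(\tau'\zeta)\frac{d\tau'}{\tau'}\Big)g(\tau\zeta)\frac{d\tau}\tau.
\]

\begin{lemma}\label{lemS}
On both domains, $|\mathcal Sg(\zeta)|\le C\sup_{[0,\zeta]}|g|/m$.
\end{lemma}

\begin{proof}
Near the origin, $\alpha=d+O(\zeta^2)$. On $\Dr$ we also have $\alpha=O(m)$. So the exponential is at most $C(\min(\tau|\zeta|,1)/\min(|\zeta|,1))^d$, and its product with $m(\tau\zeta)$ has a uniformly bounded integral against $d\tau/\tau$. On $\Di$, $\re\alpha$ is bounded below by a positive constant near $0$ and near infinity. So the exponential is at most $C\tau^c$.
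\end{proof}

\subsection{An oscillation lemma}

We use Landau's theorem in the following form \cite[Chapter II, Section 5]{Wid41}. Let $g\ge0$ be continuous. If $z_0$ is the supremum of the real $z$ for which $\int_0^\infty e^{zx}g(x)\,dx$ converges, and $z_0$ is finite, then this integral has no holomorphic continuation to a neighborhood of $z_0$.

\begin{lemma}\label{lemosc}
Let $\omega_1>0$. Suppose that $\mathcal T$ is holomorphic near the closed quadrant $\{\re\omega\ge\omega_1,\ \im\omega\ge0\}$ and satisfies $|\mathcal T(\omega)|\le Ce^{-c|\omega|}$ there. Then $\im\mathcal T$ has a zero in $[\omega_1,\infty)$.
\end{lemma}

\begin{proof}
Suppose not. After changing the sign of $\mathcal T$, we may assume that $g(x):=\im\mathcal T(\omega_1+x)>0$ for $x\ge0$. For small $|z|$, Cauchy's theorem gives
\[
\int_0^\infty e^{zx}\mathcal T(\omega_1+x)\,dx=i\int_0^\infty e^{izy}\mathcal T(\omega_1+iy)\,dy=:\Phi(z).
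\]
The function $\Phi$ is holomorphic for $\im z>-c$ and bounded on the real axis. Hence, near $z=0$,
\[
\int_0^\infty e^{zx}g(x)\,dx=\frac{\Phi(z)-\overline{\Phi(\bar z)}}{2i},
\]
and the right side is holomorphic in the strip $|\im z|<c$. By Landau's theorem, the integral converges and the identity holds for every real $z$. As $z\to+\infty$, the left side tends to infinity while the right side stays bounded. This is a contradiction.
\end{proof}

\section{Solutions along complex rays}

Fix a small angle $\theta\in(0,\theta_0/2)$. It will be chosen in Lemma \ref{lemfill}, in terms of $d$ and the constants of Section 2 only. Constants in this section may depend on $\theta$.

\subsection{Existence and dependence on the parameters}

Let $\mathcal U$ be the open set of pairs $(\sigma,\omega)$ such that
\[
\tfrac12<|\sigma|<2,\qquad\operatorname{dist}(\arg\sigma,\{0,\tfrac\pi2\})<2\theta,\qquad|\omega|>\omega_0,\qquad\tfrac\theta2<\arg(\sigma\omega)<\pi-\tfrac\theta2.
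\]
Here $\omega_0$ is large. We study \eqref{NF} on the ray $\zeta=\sigma r$, $r\ge0$, using the weight $m$ of the domain that contains it. A solution is called \emph{regular} if $n$ is continuous on the closed ray, $\psi$ is $C^1$ there, and $v(0)=0$.

Put $k=\sigma\omega$, and regard functions of $r$ as radial functions on $\R^d$. Then
\[
b^2L+1=k^{-2}\Delta+1,\qquad v=k^{-1}\partial_r\psi.
\]
Since $\im k\ge c|k|$, this operator has an inverse $\mathcal G$ on bounded functions. It is convolution with the Hankel kernel
\[
\Gamma_k(x)=-\frac{ik^2}4\Big(\frac k{2\pi|x|}\Big)^{d/2-1}H^{(1)}_{d/2-1}(k|x|).
\]
Scaling and the standard asymptotics of Hankel functions give a constant $c_0>0$ such that
\begin{equation}\label{kernel}
\int_{\R^d}\big(|\Gamma_k|+|k|^{-1}|\nabla\Gamma_k|\big)e^{2c_0|\omega||x|}\,dx\le C.
\end{equation}

Let $\varrho:[0,\infty)\to(0,1]$ be nondecreasing, with $\log\varrho$ Lipschitz of constant at most $c_0|\omega|$. Define
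\[
\|(\psi,n)\|_\varrho:=\sup_{r\ge0}\frac1{\varrho(r)}\max\Big\{\frac{|\psi|}m,\frac{|v|}m,|n|\Big\}.
\]
We omit the subscript when $\varrho=1$. By \eqref{kernel} and Lemma \ref{lemS},
\begin{equation}\label{linear}
\big\|\big(\mathcal Gg_1,\ \mathcal S(2\alpha_0\mathcal Gg_1+g_2)\big)\big\|_\varrho\le C\sup_{r\ge0}\frac{|g_1|+|g_2|}{m\varrho},
\end{equation}
uniformly in $\varrho$ and in $(\sigma,\omega)\in\mathcal U$.

\begin{proposition}\label{propray}
There are $\epsilon_0,\omega_0>0$ such that, for $(\sigma,\omega)\in\mathcal U$, the system \eqref{NF} has a unique regular solution on the ray with $\|(\psi,n)\|\le\epsilon_0$. It satisfies $\|(\psi,n)\|\le C|b|^2$. The function $A(\sigma,\omega):=\psi(0)$ has the following properties.
\begin{enumerate}
\item $A$ is holomorphic on $\mathcal U$.
\item If $\omega>\omega_0$ is real and $|\arg\sigma-\pi/2|<2\theta$, then $A(\sigma,\omega)$ is real.
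\end{enumerate}
\end{proposition}

\begin{proof}
Bounded regular solutions are the fixed points of the map
\[
\mathcal K(\psi,n):=\big(\mathcal GF,\ \mathcal S(2\alpha_0\mathcal GF+G)\big),
\]
where $F$ and $G$ are evaluated at $(\psi,v,n)$. By \eqref{coef} and \eqref{linear}, $\|\mathcal K(0)\|\le C|b|^2$. The Lipschitz bounds in Lemma \ref{lemnormal} are pointwise. So, if $\epsilon_0$ is small and $\omega_0$ is large,
\begin{equation}\label{contract}
\|\mathcal K(X)-\mathcal K(Y)\|_\varrho\le\tfrac12\|X-Y\|_\varrho\qquad\text{whenever }\|X\|,\|Y\|\le\epsilon_0.
\end{equation}
Taking $\varrho=1$ gives existence, uniqueness and the bound.

For each fixed $r$, the Picard iterates of $(\psi,v,n)$ starting from $0$ are holomorphic in $(\sigma,\omega)$. They converge uniformly. This proves (1).

The ray, the equation on it and the norm do not depend on $|\sigma|$. By uniqueness, neither does $A$. Since $A$ is holomorphic, it is locally constant in $\sigma$. It therefore suffices to prove (2) for $\sigma=i$.

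On the imaginary axis, $f_0$, $\nu$ and $\kappa$ are real and $w_0$ is imaginary. For real $b$, the system \eqref{mass}--\eqref{bern} on that axis is invariant under $(f,w)\mapsto(\bar f,-\bar w)$. This is the map $(\psi,n)\mapsto(\bar\psi,\bar n)$. By uniqueness, $\psi$ is real.
\end{proof}

\begin{lemma}\label{lemgerm}
If $\omega_0$ is large, then near $\zeta=0$ the solution in Proposition \ref{propray} is the restriction of an even holomorphic solution of \eqref{NF}. If $b$ and $A(\sigma,\omega)$ are real, this solution is real on the real axis.
\end{lemma}

\begin{proof}
A regular solution with $\psi(0)=A$ satisfies
\begin{equation}\label{volterra}
\psi=A+\frac1b\int_0^\zeta v,\qquad v=\frac\zeta b\int_0^1\tau^{d-1}(F-\psi)(\tau\zeta)\,d\tau,\qquad n=\mathcal S(2\alpha_0\psi+G).
\end{equation}
Insert the first formula into the term $2\alpha_0\psi$ of the third. On a disc of radius much smaller than $|b|$, the right sides then define a contraction on a fixed small ball of triples $(\psi,v,n)$, because $|A|\le C|b|^2$. This holds both for holomorphic functions on the disc and for continuous functions on one of its radii. The two fixed points therefore agree on the radius. The iteration preserves the parity of $(\psi,v,n)$. It also preserves reality when $A$ and $b$ are real.
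\end{proof}

\subsection{Exponential closeness}

\begin{lemma}\label{lemquasi}
For all sufficiently small complex $b\ne0$, there are even holomorphic functions $\psi_*,n_*$ on $\{|\zeta|<R_0/2\}$ which solve \eqref{NF} up to errors bounded by $Ce^{-c/|b|}$. The functions $\psi_*$, $b\partial\psi_*$ and $n_*$ are bounded by $C|b|^2$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$, and let $B_j$ be the disc of radius $R_0-j\Lambda|b|$. If $g$ is even and holomorphic on $B_j$, Cauchy's estimates give
\[
\sup_{B_{j+1}}|b\partial g|\le\Lambda^{-1}\sup_{B_j}|g|,\qquad\sup_{B_{j+1}}|b^2Lg|\le2d\Lambda^{-2}\sup_{B_j}|g|.
\]
For the second bound we used that $|\partial g/\zeta|\le\sup_{B_{j+1}}|\partial^2g|$, since $\partial g(0)=0$.

Start from $\psi_0=n_0=0$ and define even holomorphic functions on $B_{j+1}$ by
\[
\psi_{j+1}:=F(\zeta,\psi_j,b\partial\psi_j,n_j)-b^2L\psi_j,\qquad
n_{j+1}:=\mathcal S\big(2\alpha_0\psi_{j+1}+G(\zeta,\psi_j,n_j)\big).
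\]
Let $d_j$ be the supremum of $|\psi_{j+1}-\psi_j|+|n_{j+1}-n_j|$ over $B_{j+1}$. Then $d_0\le C|b|^2$. As long as the iterates are bounded by $|b|$, Lemmas \ref{lemnormal} and \ref{lemS} give
\[
d_j\le C(\Lambda^{-2}+|b|)\,d_{j-1}.
\]
Fix $\Lambda$ large and take $|b|$ small. By induction, $d_j\le2^{-j}d_0$ and the iterates are bounded by $2d_0$.

Take $(\psi_*,n_*)=(\psi_j,n_j)$ with $j=\lfloor R_0/(2\Lambda|b|)\rfloor-1$. The errors in the two equations are $\psi_j-\psi_{j+1}$ and $G(\zeta,\psi_{j-1},n_{j-1})-G(\zeta,\psi_j,n_j)$. Both are $O(2^{-j})$ on $B_{j+1}$, which contains $\{|\zeta|<R_0/2\}$.
\end{proof}

\begin{proposition}\label{propexp}
If $\omega_0$ is large, $(\sigma_1,\omega),(\sigma_2,\omega)\in\mathcal U$ and $|\sigma_1|=|\sigma_2|=1$, then
\[
|A(\sigma_1,\omega)-A(\sigma_2,\omega)|\le Ce^{-c|\omega|}.
\]
\end{proposition}

\begin{proof}
Let $X=(\psi,n)$ be the solution on one of the two rays. Let $X_*$ be the restriction of $(\psi_*,n_*)$ to that ray, multiplied by a smooth cutoff which equals $1$ for $r\le R_0/4$ and vanishes for $r\ge R_0/3$. Then $\|X_*\|\le\epsilon_0$. Moreover, $X_*$ solves \eqref{NF} up to errors which are $O(e^{-c|\omega|})$ for $r\le R_0/4$ and $O(m)$ elsewhere.

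Choose
\[
\varrho(r)=\exp\big(c_1|\omega|\min(r-R_0/4,\,0)\big),
\]
with $c_1\in(0,c_0]$ so small that these errors are $O(m\varrho)$. By \eqref{linear}, $\|X_*-\mathcal K(X_*)\|_\varrho\le C$. Since $\varrho\ge\varrho(0)>0$, the norm $\|X-X_*\|_\varrho$ is finite. By \eqref{contract}, it is at most $2C$. Evaluating at $r=0$ gives
\[
|A(\sigma,\omega)-\psi_*(0)|\le Ce^{-c_1R_0|\omega|/4}.
\]
The number $\psi_*(0)$ does not depend on the ray, so the claim follows.
\end{proof}

\section{Proof of the existence of profiles}

\subsection{Selection of the parameter}

\begin{lemma}\label{lemselect}
There are real numbers $\omega_j\to+\infty$ for which $A(e^{i\theta},\omega_j)$ is real.
\end{lemma}

\begin{proof}
Put $\sigma_1=e^{i\theta}$ and $\sigma_2=e^{i(\pi/2-\theta)}$. If $0\le\arg\omega\le\pi/2$, then $\sigma_1\omega$ and $\sigma_2\omega$ have arguments in $[\theta,\pi-\theta]$. By Propositions \ref{propray} and \ref{propexp}, the function
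\[
\mathcal T(\omega):=A(\sigma_1,\omega)-A(\sigma_2,\omega)
\]
satisfies the hypotheses of Lemma \ref{lemosc} for every $\omega_1>\omega_0$. So $\im\mathcal T$ has arbitrarily large real zeros. For real $\omega$, Proposition \ref{propray}(2) gives $\im\mathcal T(\omega)=\im A(\sigma_1,\omega)$.
\end{proof}

\subsection{Continuation to the real axis}

Let $b=b_j:=1/\omega_j$ with $j$ large. By Lemma \ref{lemgerm}, we have a holomorphic solution near $0$ which is real on the real axis. It continues along the ray $\arg\zeta=\theta$ and, by reflection, along the ray $\arg\zeta=-\theta$. We now fill in the sector between them.

\begin{lemma}\label{lemfill}
If $\theta$ was chosen small enough and $j$ is large, the solution extends holomorphically to the closed sector $|\arg\zeta|\le\theta$. There it satisfies
\begin{equation}\label{sectorbound}
|\psi|/m+|v|/m+|n|\le Cb^2.
\end{equation}
\end{lemma}

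\begin{proof}
Put $y_\pm:=\psi\pm iv$. For $X>0$, let $I_X$ be the vertical segment $\{X+iY:|Y|\le X\tan\theta\}$, and define
\[
\mathcal M(X):=\max_{I_X}\max\big\{(1+X)^2|y_+|,\ (1+X)^2|y_-|,\ |n|\big\}.
\]
On $I_X$ we have $m\le(1+X)^{-2}\le4m$. Suppose that the solution is defined on the part of the sector where $\re\zeta\le X$, and that $\mathcal M:=\mathcal M(X)\le b$. Along $I_X$, the first equation of \eqref{NF} reads
\[
b\,\partial_Yy_\pm=\pm y_\pm\mp\Big(F-\frac{(d-1)b}\zeta v\Big).
\]
We integrate the equation for $y_+$ downward from the top of $I_X$, and the equation for $y_-$ upward from the bottom. In both cases the exponential factor decays at rate $1/b$. The endpoint values are controlled by Proposition \ref{propray}. We estimate $F$ by \eqref{FG} and the integral of the exponential. We estimate the term containing $v$ by the length $2X\tan\theta$ of $I_X$ and the inequality $|\zeta|\ge X$. The result is
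\[
(1+X)^2|y_\pm|\le C_\theta b^2+C(b\mathcal M+\mathcal M^2)+2(d-1)\tan\theta\,\mathcal M.
\]
Integrating \eqref{slow} along $I_X$ gives
\[
|n|\le C_\theta b^2+C\tan\theta\,\mathcal M.
\]
The constant $C$ in these two inequalities comes from Section 2 and does not depend on $\theta$. We fix $\theta$ so that $(2d+C)\tan\theta\le1/4$. For small $b$, it follows that
\begin{equation}\label{boot}
\mathcal M(X)\le b\quad\Longrightarrow\quad\mathcal M(X)\le2C_\theta b^2\le b/2.
\end{equation}

Let $X_*$ be the supremum of those $X$ for which the solution extends to a neighborhood of the triangle $\{|\arg\zeta|\le\theta,\ \re\zeta\le X\}$, with $\mathcal M\le b$ on $(0,X]$. By Lemma \ref{lemgerm} and continuity, $X_*>0$. Suppose that $X_*$ is finite. By \eqref{boot}, the values of $(\psi,v,n)$ remain bounded as $\re\zeta\uparrow X_*$. Cauchy's existence theorem, applied with a uniform radius at points close to $I_{X_*}$, extends the solution across $I_{X_*}$. By \eqref{boot} and continuity, $\mathcal M\le b$ persists slightly beyond $X_*$. This is a contradiction. Hence $X_*=\infty$, and \eqref{boot} gives \eqref{sectorbound}.
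\end{proof}

\subsection{Asymptotics and monotonicity}

\begin{proof}[Proof of Theorem \ref{main}]
Define $(f,w)$ by \eqref{change} and $P=P_j$ by \eqref{madelung}. The functions $f$ and $w$ are real-analytic and real on $[0,\infty)$. Near $0$, $f$ is even and $w$ is odd. So $P$ is a real-analytic radial solution of \eqref{P} on $\R^d$ without zeros. By \eqref{sectorbound}, $|f-f_0|\le Cb^2$.

\emph{Behavior at infinity.} In a sector around the positive real $\rho$-axis, \eqref{sectorbound} gives $\eta=O(|\rho|^{-4})$. Also
\[
w_0^2=\frac{\rho^2}4-1+V=\frac{\rho^2}4-1+O(|\rho|^{-2}),\qquad\frac{w_0}\rho\to\frac12.
\]
Therefore
\[
w=\frac\rho2-\frac1\rho+O(|\rho|^{-3}).
\]
By Cauchy's estimates, this expansion can be differentiated in a smaller sector. Then \eqref{mass} yields $2wf'=-a+O(|\rho|^{-2})$, so that $f'=-a/\rho+O(|\rho|^{-3})$. Inserting both expansions in \eqref{madelung} gives the first statement of \eqref{tail}, in a complex sector of the radial variable and with $B\ne0$. The second statement follows from Cauchy's estimates.

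\emph{Monotonicity.} Let $\zeta>0$. By \eqref{euler} and Lemmas \ref{lemq} and \ref{lemaxes},
\[
-\partial f_0=\frac{a\rho\,q(h)}{N\Omega}\ge\frac{c\zeta}{(1+\zeta)^2}.
\]
We have $\partial f=\partial f_0+\partial\psi+H$, with $H$ as in \eqref{H}. By \eqref{sectorbound},
\[
|H|\le\frac{Cb^2\zeta}{(1+\zeta)^2},\qquad|\partial\psi|\le\frac{Cb}{(1+\zeta)^2}.
\]
Hence $\partial f<0$ for $\zeta\ge\Lambda b$, where $\Lambda$ does not depend on $j$.

It remains to treat $0<\zeta\le\Lambda b$. Put $\Psi_j(x):=b^{-2}\psi(bx)$. By \eqref{sectorbound}, the functions $\Psi_j$ and their derivatives are uniformly bounded on the closed sector. By \eqref{FG}, $b^{-2}F\to-e_0(0)$ uniformly for bounded $x$. The second formula of \eqref{volterra} becomes
\begin{equation}\label{resc}
\frac{d\Psi_j}{dx}(x)=x\int_0^1\tau^{d-1}\big(-e_0(0)-\Psi_j(\tau x)+o(1)\big)\,d\tau,
\end{equation}
locally uniformly in $x$. Any locally uniform limit of a subsequence of $\Psi_j$ therefore equals $-e_0(0)$ plus a multiple of the Bessel solution $x^{1-d/2}J_{d/2-1}(x)$. That solution is unbounded on the ray $\arg x=\theta$, so the multiple is zero.

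Thus $\Psi_j\to-e_0(0)$ locally uniformly. By \eqref{resc}, $|\partial\psi(\zeta)|\le o(1)\zeta$ for $0<\zeta\le\Lambda b$. So $\partial f<0$ there as well, for large $j$. Discarding finitely many indices completes the proof.
\end{proof}

\section{Proof of blow-up in the energy space}

Let $0<s<1$ and fix an admissible profile. Constants may now depend on it. Write $g(u)=|u|^{p-1}u$ and $\Delta_\gamma=\Delta+\gamma\delta$.

By \eqref{tail}, we have $|\partial_x^\alpha U|\le C_\alpha|x|^{-a-|\alpha|}$, and $U(t,x)\to U_0(x):=B|x|^{-a-i/b}$ for $x\ne0$. Locally away from $x=0$, the modulus $|U|$ is bounded below, so the equation bounds all time derivatives. Thus $U$ is smooth up to $t=0$ away from $x=0$.

\subsection{An approximate solution}

For $R>0$, choose a radial function $\chi\in C_c^\infty$ with values in $[0,1]$. We require that $\chi=1$ on $|x|\le R$, that $\chi>0$ exactly on $|x|<2R$, and that $\chi=\exp(-1/(2R-|x|))$ just inside the sphere $|x|=2R$. Let
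\begin{equation}\label{bump}
\varphi(x)=\mu_1e^{i\xi\cdot x}\chi(\mu_2(x-x_0)),\qquad\mu_1,\mu_2>0.
\end{equation}
In the even case we use $\varphi(x)+\varphi(-x)$ instead, and call this sum $\varphi$. Put
\[
W(t):=\sum_{j=1}^J\big(\chi U(t)\big)(\cdot-x_j)+\varphi.
\]
We take $R$ small and $x_0$ far away, so that all the pieces have disjoint supports, which avoid the origin if $\gamma<0$.

Since $2a<d$, we have $M(\chi U(t))\to M(\chi U_0)$, and this number is small when $R$ is small. Since $E_0(U(t))=0$, the energy $E_0(\chi U(t))=E_0(\chi U(t))-E_0(U(t))$ is an integral over $|x|\ge R$. It converges as $t\to0^-$ by dominated convergence.

At fixed mass, the energy of \eqref{bump} has the form
\[
C_1|\xi|^2+C_2\mu_2^2-C_3\mu_2^{d(p-1)/2},\qquad C_1,C_2,C_3>0.
\]
It takes every real value, because $d(p-1)/2>2$. We may therefore choose $R$, and then $\varphi$, so that
\begin{equation}\label{ME}
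M(W(t))\to M_*,\qquad E_\gamma(W(t))\to E_*\qquad\text{as }t\to0^-.
\end{equation}

\begin{lemma}\label{lemapp}
For every integer $\ell\ge1$ there is a smooth function $u_\ell$, defined for $-1\le t<0$ and supported in the support of $W$, with the following properties. It equals $W$ in a fixed neighborhood of each $x_j$, and $u_\ell(t)-W(t)\to0$ in $C^1$. The error
\[
\mathcal R:=i\partial_tu_\ell+\Delta_\gamma u_\ell+g(u_\ell)
\]
satisfies $\|\mathcal R(t)\|_{L^2}\le C_\ell|t|^\ell$ for small $|t|$. If $W$ is even, so is $u_\ell$.
\end{lemma}

\begin{proof}
The supports are disjoint and the potential vanishes on them, so we treat one piece at a time. Consider $\chi U$. On $0<|x|<2R$ the function $z_0:=\chi U_0$ has no zeros, and $g$ is smooth away from $0$. Thus there is a unique formal solution $\sum_{k\ge0}t^kz_k(x)$ of \eqref{NLS} there, with smooth coefficients. On $0<|x|<R$, the $z_k$ are the Taylor coefficients of $U$ at $t=0$.

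Let $Z:=\sum_{k\le\ell}t^kz_k$, extended by zero for $|x|\ge2R$. Let $\chi_1$ be a radial cutoff supported in $|x|<R$ and equal to $1$ on $|x|\le R/2$. Define
\[
u_\ell:=\chi_1U+(1-\chi_1)Z.
\]
The error vanishes for $|x|\le R/2$. By Taylor's formula, it is $O(|t|^\ell)$ on compact subsets of $\{R/2\le|x|<2R\}$.

Near the outer boundary, put $\varsigma=2R-|x|$. Since $g(\chi z)=\chi^pg(z)$, induction shows that $z_k/\chi$ and each of its derivatives grow at most like a power of $1/\varsigma$. Also $|z_0/\chi|\ge c$. Choose $\epsilon>0$ small depending on $\ell$. Where $\varsigma\ge|t|^\epsilon$, we have $|Z-z_0|\le|z_0|/2$, and Taylor's formula bounds the error by
\[
C_\ell|t|^\ell\chi\varsigma^{-C_\ell}\le C_\ell'|t|^\ell.
\]
Where $\varsigma\le|t|^\epsilon$, each term of the error is $O(\chi\varsigma^{-C_\ell})$, which is again $O(|t|^\ell)$.

For $\varphi$, take the Taylor polynomial $Z$ with $z_0=\varphi$ and argue in the same way. The construction respects evenness.
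\end{proof}

\subsection{Backward integration}

\begin{proof}[Proof of Theorem \ref{mainH1}]
By scaling and \eqref{tail}, for $|t|$ small depending on $\ell$,
\begin{equation}\label{sizes}
\|u_\ell\|_{L^\infty}^{p-1}\le C_0|t|^{-1},\qquad\|\partial_tu_\ell\|_{L^2}+\|\Delta_\gamma u_\ell+g(u_\ell)\|_{L^2}\le C_\ell|t|^{-1},
\end{equation}
where $C_0$ does not depend on $\ell$. Let $t_n\uparrow0$, and let $u^n$ solve \eqref{NLS} with $u^n(t_n)=u_\ell(t_n)$. Put $\varepsilon=u^n-u_\ell$. We work on an interval ending at $t_n$, contained in $[-T,t_n]$, on which $\|\varepsilon\|_{H^1}\le1$.

\emph{The $L^2$ estimate.} Let $\mathsf q=4(p+1)/(d(p-1))$, which exceeds $2$ because $s<1$. The group $e^{it\Delta_\gamma}$ satisfies the Strichartz estimates for the pairs $(\infty,2)$ and $(\mathsf q,p+1)$; see \cite{Caz03}, and \cite[Section 3.1]{BaVi16} for $\gamma<0$. We have
\[
|g(u_\ell+\varepsilon)-g(u_\ell)|\le C(|u_\ell|^{p-1}+|\varepsilon|^{p-1})|\varepsilon|.
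\]
Let $I\subset[(1+\tau)t,t]$ be an interval with right endpoint $t$, where $0<\tau\le1$. Let $S$ be the norm of $\varepsilon$ in $L^\infty_IL^2\cap L^{\mathsf q}_IL^{p+1}$. By \eqref{sizes} and the embedding $H^1\subset L^{p+1}$,
\[
S\le C\|\varepsilon(t)\|_{L^2}+C\big(C_0\tau+|I|^{1-2/\mathsf q}\big)S+C_\ell|t|^{\ell+1}.
\]
Fix $\tau$ small, independently of $\ell$. For small $T$ we get
\[
S\le C_1\|\varepsilon(t)\|_{L^2}+C_\ell|t|^{\ell+1},
\]
with $C_1$ independent of $\ell$. Take $\ell$ so large that $(1+\tau)^\ell\ge2C_1$. Iterating from $\varepsilon(t_n)=0$ gives
\begin{equation}\label{L2}
\|\varepsilon(t)\|_{L^2}\le C_\ell|t|^\ell,
\end{equation}
uniformly in $n$.

\emph{The $H^1$ estimate.} We have
\[
\Big|\frac d{dt}E_\gamma(u_\ell)\Big|\le\|\mathcal R\|_{L^2}\|\partial_tu_\ell\|_{L^2}\le C_\ell|t|^{\ell-1}.
\]
By conservation of energy, $|E_\gamma(u^n)-E_\gamma(u_\ell(t))|\le C_\ell|t|^\ell$. On the other hand, expanding the energy and using \eqref{sizes},
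\begin{equation}\label{expand}
\begin{aligned}
E_\gamma(u_\ell+\varepsilon)-E_\gamma(u_\ell)&=\frac12\|\nabla\varepsilon\|_{L^2}^2+\frac{|\gamma|}2|\varepsilon(0)|^2\\
&\quad+O\big(|t|^{-1}\|\varepsilon\|_{L^2}+\|\varepsilon\|_{L^{p+1}}^{p+1}\big).
\end{aligned}
\end{equation}
By the Gagliardo--Nirenberg inequality, $\|\varepsilon\|_{L^{p+1}}^{p+1}\le C\|\varepsilon\|_{L^2}^{p+1-d(p-1)/2}$, and this exponent is positive. If $\ell$ is large, \eqref{L2} therefore gives
\[
\|\varepsilon(t)\|_{H^1}\le C_\ell|t|^2.
\]
For small $T$ this improves the assumed bound. By continuity and the blow-up alternative, $u^n$ exists on $[-T,t_n]$ and satisfies this estimate there.

\emph{Passage to the limit.} On compact subintervals of $[-T,0)$, the sequence $u^n$ is bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$. A subsequence converges, locally in $L^2$ and weakly in $H^1$ at each time, to a weak solution $u$. It satisfies $\|u(t)-u_\ell(t)\|_{H^1}\le C_\ell|t|^2$. By uniqueness, $u$ is a strong solution. It is even if $W$ is even.

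By Lemma \ref{lemapp}, $u(t)-W(t)\to0$ in $H^1$. Finally, \eqref{ME}, Lemma \ref{lemapp} and \eqref{expand} give $M(u)=M_*$ and $E_\gamma(u)=E_*$.
\end{proof}

\appendix
\section{Concluding remark}

We indicate what the argument leaves open. It produces the profiles with small $b$, and gives no formula for $b_j$. It says nothing about the profile with the largest $b$, which is the one seen in simulations. We do not study stability, and we do not claim that every blow-up solution is self-similar. Theorem \ref{mainH1} is proved only for $s_c<1$.

The restriction $s_c<\sqrt d$ is natural for the method. The quantity $q(h_*)$ vanishes at $s_c=\sqrt d$ and is negative beyond it, and Lemma \ref{lemaxes}(2) then fails as stated. The range $\sqrt d\le s_c<d/2$ is nonempty only for $d\ge5$. We do not know whether admissible profiles exist there.

\end{document}
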